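# SRB measures for smooth maps with critical points, without domination or slow recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cruz and Varandas proved that the non-uniformly expanding points of a partially hyperbolic local diffeomorphism are covered by the basins of finitely many SRB measures. We extend this to arbitrary $C^r$ maps in any dimension. Critical points and lack of domination are allowed, at the cost of an explicit penalty on the expansion rate. The penalty disappears in their setting and for $C^\infty$ maps. In general, a rate above $R(f)/r$ suffices. In particular, for $C^\infty$ maps the Alves–Bonatti–Viana theorem on absolutely continuous measures holds with no hypothesis on the critical set.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $f:M\to M$ be $C^r$ with $r>1$ real. Put
$$R(f)=\lim_n\tfrac1n\log^+\sup\|Df^n\|.$$
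The basin $\mathcal B(\mu)$ is the set of points whose empirical measures $\frac1n\sum_{j<n}\delta_{f^jx}$ converge to $\mu$.

### 1.1 Previous results

Cruz and Varandas [CV, Theorem A] work in the following setting.

**(CV)** $f$ is a $C^{1+\alpha}$ local diffeomorphism, and $U$ is open with $f(\overline U)\subset U$. On $U$ there is a continuous, invariant, uniformly contracted bundle $E^s$. There is also a continuous forward invariant cone field $C$ around a complementary $k$-dimensional bundle. The cone dominates $E^s$: we have $\|Df|E^s_x\|\le\lambda\, m_1(x)$ with $\lambda<1$, where
$$m_q(x)=\min\{|Df^q(x)v|:v\in C(x),\ |v|=1\}.$$

They prove that, for $c>0$, finitely many hyperbolic SRB measures have basins covering almost every $x\in U$ with $\liminf\frac1n\sum_{j<n}\log m_1(f^jx)\ge c$.

The strongest related results known to me are these.

* **With domination.** For diffeomorphisms the result is due to Alves, Bonatti and Viana [ABV]. In [ADLP], $\liminf$ is replaced by $\limsup$. The contraction hypothesis is relaxed in [BY, CM].
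* **With critical points.** In general dimension, [ABV] and Pinheiro [P] construct absolutely continuous measures, assuming a non-degenerate critical set and slow recurrence to it. Solano [S] asks whether slow recurrence is necessary. In dimension one it is not, by Keller [K] and Delplanque [D]. The latter treats all $C^r$ maps with exponent above $R(f)/r$.
* **Without domination.** Burguet [B2] treats surface diffeomorphisms with exponent above $R(f)/r$; see also [BCS]. Ben Ovadia and Burguet [BB] treat diffeomorphisms in any dimension. They prove basin covering under a transverse contraction hypothesis, which is unnecessary for $k=d-1$. Their threshold is $\frac{3k^2}{r-1}\max\{R(f),R(f^{-1})\}$. They leave finiteness open, including for $k=d-1$ (remarks after their Theorems 3 and 4).

A work entitled *SRB measures for $C^r$ surface endomorphisms* is cited in arXiv:2610.29814. I have not seen it, and I claim no novelty for $d\le2$.

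### 1.2 Statements

Fix $1\le k\le d$. An ergodic measure has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d\ge-\infty$. Set $\lambda_{d+1}=-\infty$.

Two backward orbits $(y^j)_{j\ge0}$ and $(\tilde y^j)_{j\ge0}$ lie in the same *unstable set* if $\operatorname{dist}(y^j,\tilde y^j)\to0$ exponentially. A Borel set $Z$ of backward orbits is *$u$-null* if, for every unstable set $W$, the set $\{y^0:(y^j)\in Z\cap W\}$ has zero $k$-dimensional Hausdorff measure.

An **SRB measure of index $k$** is an ergodic probability $\mu$ such that:

1. $\lambda_k>0>\lambda_{k+1}$;
2. the natural extension of $\mu$ vanishes on $u$-null sets;
3. $\mathcal B(\mu)$ has positive volume.

Condition 2 is absolute continuity along unstable manifolds, stated without partitions. For $k=d$ it gives $\mu\ll\mathrm{Leb}$. By condition 3 there are at most countably many such measures.

An ergodic measure is **exceptional** if it has positive entropy, $\lambda_k>0$ and $\lambda_{k+1}\ge0$. A compact set $\Lambda$ with $f(\Lambda)\subset\Lambda$ is **admissible** if it carries no exceptional measure. Each of the following implies admissibility:

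* $k=d$;
* $f$ is a diffeomorphism and $k=d-1$, by Ruelle's inequality for $f^{-1}$;
* $\Lambda$ has a uniformly contracted invariant bundle of codimension $k$;
* $\|\wedge^{k+1}Df\|\le1$ on $\Lambda$.

Let $B$ denote closed unit balls. For a linear map $A$ and a $k$-plane $T$, put $m=m(A,T)=\min\{|Av|:v\in T,\ |v|=1\}$. For $m>0$ and $\delta>0$, let $\Gamma_\delta(A,T)$ be the least $\Gamma\ge\max\{1,\delta/m\}$ such that
$$A(B)\subset\Gamma\cdot\big(A(B\cap T)+mB\big).$$
It measures the failure of domination and the closeness to a critical point. Always
$$\Gamma_\delta(A,T)\le\max\{\|A\|,\delta\}/m.\tag{1}$$

Fix $\theta>1/(r-1)$ and put $\phi_\delta=\log m-\theta\log\Gamma_\delta$. For a $k$-plane $T\subset T_xM$, write $T_j=Df^j(x)T$ and
$$\Psi_{p,\delta}(x,T)=\limsup_n\frac1n\sum_{j<n}\phi_\delta\big(Df^p(f^jx),T_j\big).$$
This and similar quantities are $-\infty$ if some $Df^j(x)$ is not injective on $T$.

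**Theorem A.** *There is $K=K(M,r,\theta)$ such that the following holds for every $C^r$ map $f:M\to M$, every $p\ge1$ and every $\delta>0$. For an embedded $C^r$ $k$-disc $\Sigma\subset M$, let*
$$H(\Sigma)=\{x\in\Sigma:\Psi_{p,\delta}(x,T_x\Sigma)>K\}.$$

*(a) For $\mathrm{Leb}_\Sigma$-almost every $x\in H(\Sigma)$, either $x$ lies in the basin of an SRB measure of index $k$, or some limit of its empirical measures gives positive weight to exceptional ergodic components.*

*(b) If $\Lambda$ is admissible, there are finitely many SRB measures of index $k$ on $\Lambda$, independent of $\Sigma$, whose basins contain $\mathrm{Leb}_\Sigma$-almost every $x\in H(\Sigma)$ attracted to $\Lambda$.*

Since $K$ does not depend on $p$, it is negligible for large $p$. To state the consequences, define
$$\chi_q(x,T)=\limsup_n\frac1{nq}\sum_{j<n}\log m\big(Df^q(f^jx),T_j\big),$$
$$\chi_{k,q}(x)=\limsup_n\frac1n\Big(\log\|\wedge^kDf^n(x)\|-\frac1q\sum_{j<n}\log^+\|\wedge^{k-1}Df^q(f^jx)\|\Big).$$
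The second is at least the exponent $\lambda_{k,q}$ of [BB]. For $k=1$ it is the usual upper Lyapunov exponent. In the next two corollaries $r=\infty$ is allowed, with $R(f)/r=0$.

**Corollary B.** *Let $\Lambda$ be admissible, $q\ge1$ and $c>R(f)/r$. There are finitely many SRB measures of index $k$ whose basins contain, among the points attracted to $\Lambda$:*

* *$\mathrm{Leb}_\Sigma$-almost every $x$ with $\chi_q(x,T_x\Sigma)>c$, for every $C^r$ $k$-disc $\Sigma$;*
* *Lebesgue almost every $x\in M$ with $\chi_{k,q}(x)>c$.*

Taking $\Lambda=M$ gives two cases with no further hypothesis.

**Corollary C.** *Let $c>R(f)/r$.*

*(i) For any $C^r$ map $f$, finitely many ergodic absolutely continuous invariant probabilities, with all exponents positive, have basins covering almost every $x$ with*
$$\liminf_n\frac1n\sum_{j<n}\log\|Df(f^jx)^{-1}\|<-c.$$

*(ii) For any $C^r$ diffeomorphism and any $q$, finitely many SRB measures of index $d-1$ have basins covering almost all of $\{\chi_{d-1,q}>c\}$.*

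**Corollary D.** *Assume (CV). For $q\ge1$ and $c>0$, almost all of*
$$H_{q,c}=\Big\{x\in U:\limsup_n\frac1{nq}\sum_{j<n}\log m_q(f^jx)>c\Big\}$$
*is covered by the basins of finitely many SRB measures of index $k$. Conversely, every point of $U$ in the basin of such a measure lies in some $H_{q,c}$.*

### 1.3 What is new

Corollary D shows that Theorem A contains the existence, finiteness and covering theorem of [CV], in the same regularity and under a hypothesis that is also necessary. There are three advances over the other results above.

1. Critical points are allowed in every dimension, with no non-degeneracy and no slow recurrence.
2. The threshold is $R(f)/r$ for every $k$ and $d$. This improves [BB] even for diffeomorphisms. It cannot be lowered in general, by Burguet's one-dimensional example [B1, Appendix A].
3. Finiteness holds without domination. Corollary C(ii) gives the codimension-one finiteness hoped for in [BB], at every level $c>0$ when $r=\infty$.

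Section 7 also shows that the averages in Corollary C(i) cannot be replaced by Lyapunov exponents.

Several ideas are borrowed. Polynomial approximation of a high iterate is due to Yomdin [Y]. Our good times are relatives of hyperbolic times [ABV] and geometric times [B2]. A penalty for lack of domination appears in [CDP], measures on spaces of discs in [BB], and finiteness by compactness in [BV]. Section 5 adapts Pesin's absolute continuity argument. The main new tool is the exact decomposition of Section 3.

## 2. Preliminaries

Embed $M$ isometrically in $\mathbb R^N$ with $N>d$. Extend $f$ to a compactly supported $C^r$ map of $\mathbb R^N$ equal to $f\circ\pi$ near $M$, where $\pi$ is the nearest-point projection. This leaves $m$ and $\Gamma_\delta$ unchanged and only adds exponents equal to $-\infty$. Put
$$g=f^p,\qquad \Phi=\max\{1,\log\sup\|Dg\|\}.$$
For $z=(y,T)$ write $m(z)=m(Dg(y),T)$ and $\phi(z)=\phi_\delta(Dg(y),T)$. Then $\phi\le\log m\le\Phi$.

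Write $s=r-1=b+\alpha$ with $b\ge0$ an integer and $0<\alpha\le1$. Put $\beta=\min\{s,1\}$ and
$$\|F\|_s=\sum_{i\le b}\sup|D^iF|+\text{Höl}_\alpha(D^bF).$$
Let $Q=(0,1)^k$. Cubes are open, $|I|$ is the side of the cube $I$, and $a_I:Q\to I$ is the homothety onto $I$.

**In Sections 2–4, constants $C$ depend only on $N,r,\theta$, and never on $g$ or $\delta$.** We use four standard facts.

**(F1)** The norm $\|\cdot\|_s$ is submultiplicative up to a constant, and is controlled under left composition with smooth functions. If $\zeta:Q\to Q$ and $\|D\zeta\|_s\le C$, then $\|F\circ\zeta\|_s\le C'\|F\|_s$. If $D\zeta=V\circ\zeta$ with $\|V\|_s\le1$, repeated differentiation gives $\|D\zeta\|_s\le C$.

**(F2)** For $t\in I\subset Q$, we have $\|F\circ a_I-F(t)\|_s\le C|I|^\beta\|F\|_s$.

**(F3)** (Remez inequality [BG].) If a polynomial $\varpi$ of degree at most $D$ has $\sup|\varpi|=1$ on the unit cube of $\mathbb R^l$, then $\{|\varpi|\le v\}$ has measure at most $4l\,v^{1/D}$ in that cube.

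**(F4)** (Path lifting.) Let $h:\Omega\to\mathbb R^k$ be a local diffeomorphism and $v\in\Omega$. Suppose all lifts starting at $v$ of paths of length less than $\rho$ stay in a compact subset of $\Omega$. Then $h$ has an inverse branch through $v$ on the open ball of radius $\rho$ about $h(v)$. Lifts over a connected set that agree at one point coincide.

A **chart of scale $\ell$** is a map
$$\sigma(t)=y+\ell\,O\,(t,\psi(t)),\qquad t\in Q,\quad O\in O(N),\quad\|D\psi\|_s\le1.$$
It satisfies $\ell|v|\le|D\sigma\, v|\le2\ell|v|$.

For a chart of scale $\ell\le1$, put $S=\ell^{-1}D\sigma$ and $A_t=Dg(\sigma(t))$. Let $A$ be the value of $A_t$ at the centre of $Q$. Then $\|A_\bullet-A\|_s\le C\|Dg\|_s\ell^\beta$. Fix a negative power of two $\ell_*=\ell_*(g,\delta)$ such that every chart of scale at most $\ell_*$ satisfies
$$\sup_t\|A_t-A\|\le\delta,\qquad\|(A_\bullet-A)S\|_s\le\delta.\tag{2}$$
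Let $\mathcal C$ be the set of charts of scale $\ell_*$. It is closed in the $C^1$ topology.

## 3. Cutting the image of a chart into charts

Fix a chart $\sigma$ of scale $\ell\le\ell_*$. Put $T_t=\operatorname{Im}S(t)$ and
$$F(t)=A_tS(t)=\ell^{-1}D(g\sigma)(t).$$
Write $m(t),\Gamma(t),\phi(t)$ for the values at $(A_t,T_t)$, and let $Q^*=\{t:m(t)>0\}$.

Let $F_j$ be the vector of $j\times j$ minors of $F$, with $F_0=1$. Its Euclidean norm is comparable to the product of the $j$ largest singular values of $F$.

A constant $\tau=\tau(N,r)\le1/2$ will be fixed in Lemma 2. A dyadic cube $I\subset Q$ with centre $t_I$ is **flat** if
$$F_j(t_I)\ne0\quad\text{and}\quad\|F_j\circ a_I-F_j(t_I)\|_s\le\tau|F_j(t_I)|\qquad(j=k-1,\,k).$$
Flat cubes lie in $Q^*$. By (F2), the maximal flat cubes partition $Q^*$ modulo a null set. For such a cube put
$$X_I=\sup_{t\in I}\log^+\big(\Gamma(t)^{-\theta}/|I|\big).$$

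**Lemma 1.** *The maximal flat cubes with $X_I>x$ have total measure at most $Ce^{-x/C}$.*

*Proof.* By (2), $F=AS+\delta S'$ with $\|S'\|_s\le1$. Thus $F=\tilde A\tilde S$, where $\tilde A=(A\ \ \delta\,\mathrm{Id})$ and $\tilde S=\binom{S}{S'}$ has $\|\tilde S\|_s\le C$. For $t\in Q^*$ let
$$\mathcal E_t=A_t(B\cap T_t)+m(t)B.$$
The definition of $\Gamma$ gives
$$\tilde A(B)\subset A_t(B)+2\delta B\subset3\Gamma(t)\mathcal E_t.\tag{3}$$

Let $s_1\ge\dots\ge s_k=m(t)$ be the singular values of $A_t|T_t$. The set $\mathcal E_t$ lies within distance $2s_i$ of a subspace of dimension $i-1$. So any $W:\mathbb R^k\to\mathbb R^N$ with $W(B)\subset C\mathcal E_t$ has $i$-th singular value at most $2Cs_i$. Its $j\times j$ minors are therefore bounded by $C'|F_j(t)|$.

Let $J\subset Q$ be any dyadic cube. By Taylor's formula,
$$\tilde S\circ a_J=S_J+|J|^sE_J,$$
where $S_J$ is a polynomial of degree at most $b$ and $\|E_J\|_s\le C_0$. Let $\Pi(u,E)$ be the vector of $j\times j$ minors of
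$$\tilde A\big(S_J(u)+|J|^sE\big),\qquad u\in\overline Q,\quad\|E\|\le C_0.$$
This is a polynomial of bounded degree in $(u,E)$. Let $\Pi_*$ be the maximum of $|\Pi|$. We have $F_j(a_Ju)=\Pi(u,E_J(u))$. Equivalence of norms on polynomials and (F1) give $\|F_j\circ a_J\|_s\le C\Pi_*$.

Suppose $J$ meets $Q^*$, so that $\Pi_*>0$. Freeze $E$ at a maximizing value, pair $\Pi$ with a suitable unit vector, and divide by $\Pi_*$. This gives a scalar polynomial $\varpi_{J,j}(u)$ of bounded degree with $\sup_Q|\varpi_{J,j}|=1$. It is $C$-Lipschitz.

If $t=a_J(u)\in Q^*$ and $|J|^s\Gamma(t)\le1$, then by (3) the matrix
$$\tilde A\big(S_J(u)+|J|^sE\big)=F(t)+|J|^s\tilde A\big(E-E_J(u)\big)$$
maps $B$ into $C\mathcal E_t$. Hence $|\Pi(u,E)|\le C|F_j(t)|$, and so
$$|\varpi_{J,j}(u)|\;\|F_j\circ a_J\|_s\le C|F_j(t)|.\tag{4}$$

Now let $I$ be maximal flat with $X_I>x$. Choose $t\in I$ with $|I|<e^{-x}\Gamma(t)^{-\theta}$. Let $i\ge0$ be the least integer with $2^{-is}\Gamma(t)\le1$. With $\vartheta=\theta s-1>0$, we get
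$$\rho:=2^i|I|\le Ce^{-x}2^{-i\vartheta}.$$
We may assume $x$ is large enough that $\rho\le1/2$. Then the parent of $I$ lies in a dyadic cube $J\subset Q$ of side $2^{-i}$.

The parent is not flat. By (F2), $|F_j(t)|\le C\rho^\beta\|F_j\circ a_J\|_s$ for some $j\in\{k-1,k\}$. By (4) and the Lipschitz bound,
$$|\varpi_{J,j}\circ a_J^{-1}|\le C\rho^\beta\le C\big(e^{-x}2^{-i\vartheta}\big)^\beta\quad\text{on all of }I.$$
Apply (F3), and sum over $j$, over the cubes $J$ of side $2^{-i}$, and over $i$. The total measure is at most
$$\sum_{i\ge0}C\big(e^{-x}2^{-i\vartheta}\big)^{1/C}\le C'e^{-x/C'}.\qquad∎$$

**Lemma 2.** *Modulo a null set, $Q^*$ is a countable disjoint union of sets $\zeta(Q)$, where each $\zeta:Q\to Q$ is an embedding, with the following properties.*

*(a) $g\circ\sigma\circ\zeta$ is a chart of scale $\ell_\zeta\le\ell_*$.*

*(b) $\sup\|D\zeta\|\le1/2$ and $\|D\zeta\|_s\le C$. The function $\log|\det D\zeta|$ is $\beta$-Hölder with constant $C$.*

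*(c) There are numbers $X_\zeta\ge0$ and $\eta=\eta(N,r,\theta)>0$ such that $\sum_\zeta e^{\eta X_\zeta}\,\mathrm{Leb}\,\zeta(Q)\le C$ and*
$$\ell_\zeta\ge\min\{\ell_*,\ \ell\,e^{\phi(t)-X_\zeta}\}\quad\text{for all }t\in\zeta(Q).$$

*Proof.* Fix a maximal flat cube $I$. Choose orthonormal coordinates with $\operatorname{Im}F(t_I)=\mathbb R^k\times0$. Write $F=\binom LV$ with $L$ square. At $t_I$, all $k\times k$ minors other than $\det L$ vanish.

By Cramer's rule, the entries of $VL^{-1}$ are, up to sign, such other minors divided by $\det L$. The entries of $L^{-1}$ are, up to sign, components of $F_{k-1}$ divided by $\det L$. Put $m_I=|F_k(t_I)|/|F_{k-1}(t_I)|$. Flatness gives
$$\|(VL^{-1})\circ a_I\|_s\le C\tau,\qquad\|L^{-1}\circ a_I\|_s\le\frac C{m_I},\qquad\Big\|\log\frac{\det L\circ a_I}{\det L(t_I)}\Big\|_s\le C,\tag{5}$$
with $C$ independent of $\tau\le1/2$. Flatness also gives $m_I\ge m(t)/C$ for all $t\in I$.

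Let $h:Q\to\mathbb R^k$ consist of the first $k$ coordinates of $g\circ\sigma\circ a_I$. It is a local diffeomorphism with
$$\|(Dh)^{-1}\|_s\le1/w,\qquad w=\ell\,|I|\,m_I/C.$$
Consider all inverse branches $\iota:P\to Q$ of $h$ defined on dyadic cubes $P\subset\mathbb R^k$ with $|P|\le\min\{\ell_*,w/2\}$. By uniqueness of lifts, their images are nested or disjoint.

Almost every $u\in Q$ has $h(u)$ off the dyadic hyperplanes. By (F4), such a point lies in an image $\iota(P)$ with
$$|P|\ge\min\{\ell_*,\ w\operatorname{dist}(u,\partial Q)/C\}.\tag{6}$$
So the maximal images partition $Q$ modulo a null set. By continuity, (6) holds at every point $u$ of a maximal image.

For each maximal image put $\tilde\zeta=\iota\circ a_P$ and $\zeta=a_I\circ\tilde\zeta$. Then
$$D\tilde\zeta=|P|\,(Dh)^{-1}\circ\tilde\zeta,$$
and (b) follows from (F1) and (5).

Next, $g\sigma\zeta(t)=y'+|P|\,(t,\psi'(t))$ with $D\psi'=(VL^{-1})\circ a_I\circ\tilde\zeta$. Thus $\|D\psi'\|_s\le C\tau$. Fix $\tau$ so that this is at most $1$. This proves (a), with $\ell_\zeta=|P|$.

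Finally, $w\ge\ell e^{\phi(t)-X_I}/C$ for all $t\in I$. By (6), the scale inequality in (c) holds with
$$X_\zeta=C+X_I+\log(1/d_\zeta),\qquad d_\zeta=\sup_{u\in\iota(P)}\operatorname{dist}(u,\partial Q).$$
The pieces with $d_\zeta<v$ fill a proportion at most $2kv$ of $I$. Together with Lemma 1, this gives $X_\zeta$ a uniform exponential tail, and hence the moment bound. ∎

## 4. Good times and limit states

Fix a chart $\sigma_0$ with image in $M$ and scale $\ell_0\le\ell_*$. Apply Lemma 2 repeatedly. At level $n$ we obtain disjoint **atoms** $\xi_n(Q)$, where $\xi_n=\zeta_1\circ\dots\circ\zeta_n$. Each comes with a chart $\sigma_n=g^n\sigma_0\xi_n$ of scale $\ell_n$ and a number $X_n=X_{\zeta_n}$. We regard these data as functions of a point $t$ of the atom.

The union $Q_n$ of the level-$n$ atoms is, modulo a null set, the set where $D(g^n\sigma_0)$ is injective. Put $Q_\infty=\bigcap_nQ_n$. Summing the geometric series given by Lemma 2(b), we get
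$$\sup|\det D\xi_n|\le C_*\inf|\det D\xi_n|.\tag{7}$$
By (7) and Lemma 2(c),
$$\int_{Q_n}e^{\eta(X_1+\dots+X_n)}\le C^n.$$
By Borel–Cantelli there is $K_0=K_0(N,r,\theta)>0$ such that, almost everywhere on $Q_\infty$, we have $X_1+\dots+X_n\le K_0n$ for all large $n$. **Set $K=K_0+1$.**

Put $z_j=\big(g^j\sigma_0(t),\operatorname{Im}D(g^j\sigma_0)(t)\big)$. Call $t\in Q_\infty$ **expanding** if
$$\limsup_n\frac1n\sum_{j<n}\phi(z_j)>K.$$
Call $n$ a **good time** for $t$ if $\ell_n=\ell_*$. Lemma 2(c) and $\phi\le\Phi$ give
$$\log\ell_{j+1}-\log\ell_j\ge\phi(z_j)-X_{j+1}-\Phi\,\mathbf 1_{\{j+1\text{ good}\}}.$$
Sum over $j$ and use $\ell_n\le\ell_*$. For almost every expanding $t$, there are infinitely many $n$ with
$$\sum_{j<n}\log m(z_j)\ge0,\qquad\#\{j<n:j\text{ good}\}\ge n/\Phi-O(1).\tag{8}$$

At a good time $n$, define the **history** $\gamma_n=(\gamma_n^j)_{j\ge0}$ by
$$\gamma_n^j=g^{n-j}\sigma_0\xi_n=\sigma_{n-j}\circ\zeta_{n-j+1}\circ\dots\circ\zeta_n\quad(j\le n),$$
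and $\gamma_n^j=\gamma_n^n$ for $j>n$. Then $\gamma_n^0=\sigma_n\in\mathcal C$, and $\|D\gamma_n^j\|\le2^{1-j}\ell_*$ for $j\le n$.

For each fixed $j$, the norms $\|D\gamma_n^j\|_s$ are uniformly bounded, and $|D\gamma_n^j\,v|\ge\ell_*e^{-j\Phi}|v|$. Let $Y$ be the closure in $C^1(\overline Q,\mathbb R^N)^{\mathbb N}$ of all histories, over all initial charts in $M$. It is a compact metrizable space.

Let $\mathcal G=M\times\mathrm{Gr}(k,N)$. The map
$$e:Y\times\overline Q\to\mathcal G^{\mathbb N},\qquad e(\gamma,u)=\big(\gamma^j(u),\operatorname{Im}D\gamma^j(u)\big)_{j\ge0}$$
is continuous. We write points of $\mathcal G^{\mathbb N}$ as $(z^j)=(y^j,T^j)$.

A **state** is a pair $(\hat\mu,\nu)$ satisfying:

* **(S1)** $\hat\mu$ is a shift-invariant probability on $\mathcal G^{\mathbb N}$ with $\int\log m(z^0)\,d\hat\mu\ge0$. Almost surely $g(y^1)=y^0$ and $Dg(y^1)T^1\subset T^0$.
* **(S2)** $\nu$ is a measure on $Y$ with mass in $[1/\Phi,1]$. Almost surely $g\gamma^{j+1}=\gamma^j$ and $\|D\gamma^j\|\le2^{1-j}\ell_*$ for all $j$.
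* **(S3)** $e_*(\nu\times\mathrm{Leb})\le C_*\hat\mu$.

All these conditions are weak-$*$ closed; for the integral, use upper semicontinuity of $\log m$. So the states form a compact set.

In a state, $m>0$ almost surely. Hence $\hat\mu$ is the natural extension of an invariant measure of $(y,T)\mapsto(gy,Dg(y)T)$. The law $\mu$ of $y^0$ is $g$-invariant, and we call it the **base** of the state.

For $t\in Q_\infty$, put $\hat z_j=(z_j,z_{j-1},\dots,z_0,z_0,\dots)$ and
$$\hat\mu_n=\frac1n\sum_{j<n}\delta_{\hat z_j},\qquad\nu_n=\frac1n\sum_{j<n,\ j\text{ good}}\delta_{\gamma_j}.$$

**Lemma 3.** *For almost every expanding $t$, a subsequence of $(\hat\mu_n,\nu_n)$ converges to a state.*

*Proof.* Any limit along the times in (8) satisfies (S1) and (S2). It remains to prove (S3).

Let $\varphi\ge0$ be Lipschitz on $Y\times\overline Q$. Define $Z_j(t)=\varphi(\gamma_j,\xi_j^{-1}t)$ on good atoms of level $j$, and $Z_j=0$ elsewhere. Let $W_j$ be $Z_j$ minus its mean on each level-$j$ atom, with $W_j=0$ off $Q_j$.

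For $i<j$, the function $W_i$ oscillates by $O(2^{i-j})$ on each level-$j$ atom, and $W_j$ has mean zero there. Hence $\int W_iW_j=O(2^{i-j})$, and $\int(\sum_{j<n}W_j)^2=O(n)$. Borel–Cantelli along the squares, with boundedness of the $W_j$, gives $\frac1n\sum_{j<n}W_j\to0$ almost everywhere. By (7),
$$\int\varphi\,d(\nu_n\times\mathrm{Leb})\le\frac{C_*}n\sum_{j<n}Z_j(t)+o(1).$$
Using a countable dense family, we get this for almost every $t$ simultaneously for all continuous $\varphi\ge0$. Take $\varphi=\varphi'\circ e$ with $\varphi'\ge0$ continuous. Since $e(\gamma_j,\xi_j^{-1}t)=\hat z_j$, we obtain (S3). ∎

## 5. An absolute continuity lemma

We need absolute continuity of stable holonomy for $C^{1+\beta}$ maps whose derivative may be singular. We prove the required form directly.

**Lemma 4.** *Let $G:\mathbb R^N\to\mathbb R^N$ satisfy $\|DG\|_\beta<\infty$. Let $\sigma\in\mathcal C$, let $d_*>0$, and let $E\subset Q$ have positive measure. For $u\in E$ put*
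$$y_j=G^j\sigma(u),\qquad T_j=\operatorname{Im}D(G^j\sigma)(u),\qquad m_j=m(DG(y_j),T_j).$$
*Let $d_j$ be the larger of $d_*$ and the norm of the map $\mathbb R^N/T_j\to\mathbb R^N/T_{j+1}$ induced by $DG(y_j)$. Suppose that, for each $u\in E$, all $m_j$ are positive and the Cesàro means of $\log m_j$ and of $-\log d_j$ have positive limits.*

*Then there are $a>0$ and a neighbourhood $\mathcal N$ of $\sigma$ in $\mathcal C$ with the following property. For each $\sigma'\in\mathcal N$ there is a set of $v\in Q$, of measure at least $a$, such that $|G^j\sigma'(v)-G^j\sigma(u)|\to0$ for some $u=u(v)\in E$.*

*Proof.* By Egorov's theorem we may assume that $E$ is compact, that the convergence is uniform, and that the limits are at least $3\lambda>0$. Put $\kappa=\lambda/4$ and $\varepsilon=\kappa\beta/10$. Then, for $j\le n$,
$$\prod_{i=j}^{n-1}m_i^{-1}\le Ce^{\varepsilon j-2\lambda(n-j)},\qquad\prod_{i=j}^{n-1}d_i\le Ce^{\varepsilon j-2\lambda(n-j)}.\tag{9}$$
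In this proof constants may depend on $G,\sigma,E,d_*$, but not on $u$, $n$ or $\sigma'$.

We choose a small $\rho$, and then a much smaller $\rho'$. Let $\|\sigma'-\sigma\|_{C^1}<\rho'$. Fix $u\in E$, and let $\pi_j$ be the orthogonal projection onto $T_j$. Put
$$H_j=\pi_j(G^j\sigma'-y_j),\qquad\Omega_n=\{v\in Q:|G^j\sigma'(v)-y_j|<\rho e^{-\kappa j}\text{ for }0\le j\le n\}.$$
For small $\rho$, the set $\Omega_0$ stays away from $\partial Q$.

*Step 1: derivatives on $\Omega_n$.* Let $v\in\Omega_n$. We claim that for $j\le n$, the plane $\operatorname{Im}D(G^j\sigma')(v)$ is a graph over $T_j$ with slope
$$t_j\le\rho^{\beta/2}e^{-5\varepsilon j}.$$
We have $t_0\le C\rho^\beta$. Put $e_j=\rho^\beta e^{-10\varepsilon j}$. The derivatives of $G$ at $G^j\sigma'(v)$ and at $y_j$ differ by at most $Ce_j$. So, as long as the claim holds,
$$DH_{j+1}=(DG(y_j)|T_j)(\mathrm{Id}+\Delta_j)\,DH_j,\qquad\|\Delta_j\|\le\frac{C(t_j+e_j)}{m_j}\le C\rho^{\beta/2}e^{-4\varepsilon j},$$
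$$t_{j+1}\le\frac{d_jt_j+Ce_j}{m_j(1-\|\Delta_j\|)}.$$
For small $\rho$ we have $\sum\|\Delta_j\|\le1/2$. Iterating the last inequality and using (9) gives $t_{j+1}\le C\rho^\beta e^{-7\varepsilon(j+1)}$. This closes the induction.

Thus $H_n$ is a local diffeomorphism on $\Omega_n$, and on that set
$$C^{-1}\le\frac{|\det DH_n|}{\operatorname{Jac}(DG^n(y_0)|T_0)}\le C,\qquad\|D(G^j\sigma')(DH_n)^{-1}\|\le Ce^{\varepsilon j}\quad(j\le n).\tag{10}$$

Suppose $v$ satisfies the inequalities defining $\Omega_n$ with $\rho/2$ in place of $\rho$. By (10) and (F4), $H_n$ has an inverse branch through $v$, with values in $\Omega_n$, on the ball about $H_n(v)$ of radius
$$r_n=\rho\,e^{-2\kappa n}/C.$$
We now fix $\rho$.

*Step 2: shadowing.* We construct points $v_n$ with $H_n(v_n)=0$ and
$$|G^j\sigma'(v_n)-y_j|\le C\rho'e^{-\lambda j}\qquad(j\le n).\tag{11}$$
Put $w_n=|G^n\sigma'(v_n)-y_n|$. Obtain $v_0$ by lifting the segment from $H_0(u)$ to $0$, starting at $u$. Then $w_0\le C\rho'$.

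Given $v_n$, the vector $G^{n+1}\sigma'(v_n)-y_{n+1}$ has length at most $Cw_n$. Its component normal to $T_{n+1}$ has length at most $d_nw_n+Cw_n^{1+\beta}$. Obtain $v_{n+1}$ by lifting the segment from $H_{n+1}(v_n)$ to $0$, starting at $v_n$. By (10), this moves $G^j\sigma'$ by at most $Ce^{\varepsilon j}w_n$. The slope bound and $d_n\ge d_*$ give
$$w_{n+1}\le d_nw_n\big(1+Cw_n^\beta+Ce^{-5\varepsilon n}\big).$$
As long as $w_i\le e^{-\lambda i}$, the product of the bracketed factors is bounded. Then (9) gives $w_{n+1}\le C\rho'e^{-2\lambda(n+1)}$, and summing the displacements gives (11). For small $\rho'$, these bounds preserve $w_i\le e^{-\lambda i}$ and keep every lift within the range allowed by Step 1. So the induction continues.

*Step 3: comparing measures.* Let $\varrho_n=e^{-3\kappa n}$, with $n$ large. Let $V_n'(u)$ be the image of the open ball of radius $\varrho_n$ under the branch through $v_n$. In the special case $\sigma'=\sigma$ we have $v_j=u$; call those branches $\iota_j$. Let $V_n(u)$ be the image under $\iota_n$ of the ball of radius $5\varrho_n$. By (10),
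$$\mathrm{Leb}\,V_n(u)\le C\,\mathrm{Leb}\,V_n'(u).\tag{12}$$
For $v\in V_n'(u)$ and $j\le n$,
$$|G^j\sigma'(v)-y_j|\le C\rho'e^{-\lambda j}+Ce^{\varepsilon j}\varrho_n.\tag{13}$$
For $j=n$, the slope bound shows that the left side is at most $2\varrho_n$.

We claim that $V_n'(u)\cap V_n'(\tilde u)\ne\emptyset$ implies $\tilde u\in V_n(u)$. Put $b_j=|G^j\sigma(\tilde u)-y_j|$. Then $b_n\le4\varrho_n$. By (13), $b_j/r_{j+1}$ is uniformly small for $j\le n$ when $\rho'$ is small and $n$ is large.

Use $H_j$ and $\Omega_j$ for the chart $\sigma$. We show by induction that $\tilde u$ lies in the image of $\iota_j$. For $j=0$, the segment $[u,\tilde u]$ has $\sigma$-image of length at most $2b_0<r_0$, so uniqueness of lifts applies. Suppose the assertion holds for $j<n$. The curve $\iota_j([0,H_j\tilde u])$ joins $u$ to $\tilde u$ in $\Omega_j$, and its image under $G^{j+1}\sigma$ has length at most $Cb_j<r_{j+1}$. So the curve lies in $\Omega_{j+1}$ and, by uniqueness of lifts, in the image of $\iota_{j+1}$. Since $b_n<5\varrho_n$, the claim follows.

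Take a maximal disjoint subfamily of the open sets $V_n'(u)$, $u\in E$. By the claim, the corresponding sets $V_n(u)$ cover $E$. By (12), the set $W_n=\bigcup_{u\in E}V_n'(u)$ has measure at least $a=\mathrm{Leb}(E)/C$. So does $\limsup_nW_n$.

If $v\in V_n'(u_n)$ for infinitely many $n$, let $u\in E$ be an accumulation point of these $u_n$. Then (13) gives $|G^j\sigma'(v)-G^j\sigma(u)|\le C\rho'e^{-\lambda j}$ for all $j$. ∎

## 6. Proof of Theorem A

For a $g$-invariant measure $\omega$, put $\bar\omega=\frac1p\sum_{i<p}f^i_*\omega$. If $\omega$ is $g$-ergodic, then $\bar\omega$ is $f$-ergodic. Its exponents and entropy are those of $\omega$ divided by $p$, and its basin contains the $g$-basin of $\omega$. In this section basins are taken in $\mathbb R^N$.

**Proposition 5.** *Let $(\hat\mu,\nu)$ be a state such that almost no ergodic component of its base $\mu$ is exceptional. Then there are an SRB measure $\mu_*=\bar\omega$ of index $k$ with $\operatorname{supp}\omega\subset\operatorname{supp}\mu$, an open set $\mathcal N\subset\mathcal C$, and $a>0$ such that*
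$$\nu\{\gamma:\gamma^0\in\mathcal N\}>0,\qquad\mathrm{Leb}\big(\sigma^{-1}\mathcal B(\mu_*)\big)\ge a\quad\text{for all }\sigma\in\mathcal N.$$

*Proof.* By (S3), every $\hat\mu$-almost sure property holds at $e(\gamma,u)$ for $(\nu\times\mathrm{Leb})$-almost every $(\gamma,u)$.

*Step 1: ergodic components.* For $\hat\mu$-almost every point, the forward empirical measures of $y^0$ and the backward averages $\frac1n\sum_{j<n}\delta_{y^j}$ converge to the same ergodic component of $\mu$. By (S2), the backward limit at $e(\gamma,u)$ does not depend on $u$. Call it $\omega_\gamma$. Thus, for $\nu$-almost every $\gamma$, almost every point $\gamma^0(u)$ lies in $\mathcal B(\bar\omega_\gamma)$.

Disintegrate $\nu=\int\nu_\omega\,d\bar\nu(\omega)$ over the map $\gamma\mapsto\omega_\gamma$. Let $\rho_\omega$ be the law of the backward orbit $(\gamma^j(u))_j$ under $\nu_\omega\times\mathrm{Leb}$. Let $\mu=\int\omega\,d\Theta$ be the ergodic decomposition, and let $\hat\omega$ be the natural extension of $\omega$.

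Apply (S3) to the backward orbits in a Borel set $Z$ whose backward limit lies in a Borel set $\mathcal O$ of measures. This gives
$$\int_{\mathcal O}\rho_\omega(Z)\,d\bar\nu\le C_*\int_{\mathcal O}\hat\omega(Z)\,d\Theta.$$
Hence $\bar\nu\ll\Theta$, and $\rho_\omega\ll\hat\omega$ for $\bar\nu$-almost every $\omega$. For such $\omega$ we conclude:

$(\ast)$ *Every set of full $\hat\omega$-measure contains $(\gamma^j(u))_j$ for some history $\gamma$ as in (S2) and almost every $u$.*

*Step 2: positive exponents.* The function $\log m$ is $\hat\mu$-integrable. By Kingman's theorem, the sequences
$$\tfrac1n\log m(Dg^n(y^0),T^0)\qquad\text{and}\qquad\tfrac1n\log m(Dg^n(y^n),T^n)$$
converge almost surely and in $L^1$ to the same invariant function $\lambda^u$. At $e(\gamma,u)$, (S2) gives $m(Dg^n(y^n),T^n)\ge2^{n-1}$. So $\lambda^u\ge\log2$ at almost all these points. Hence $\lambda_k(\omega)>0$ for $\bar\nu$-almost every $\omega$.

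*Step 3: positive entropy.* Let $\omega$ satisfy $(\ast)$. Cover $M$ by finitely many Euclidean balls of radius less than $\ell_*/4$. By Fubini, we can choose the radii so that the $\omega$-measures of the $(2/3)^j$-neighbourhoods of the bounding spheres are summable in $j$. Let $\mathcal A$ be the partition of $M$ generated by these balls.

By Borel–Cantelli there is a set of full $\hat\omega$-measure in which any two backward orbits with $|y^j-\tilde y^j|=O(2^{-j})$ satisfy $\mathcal A(y^j)=\mathcal A(\tilde y^j)$ for all large $j$.

Suppose $\omega$ has zero entropy. Then $\mathcal A(y^j)$ is almost surely a function of $(\mathcal A(y^i))_{i>j}$. After discarding a null set, any two orbits as above therefore satisfy $\mathcal A(y^0)=\mathcal A(\tilde y^0)$. By $(\ast)$, almost all of some $\gamma^0(Q)$ lies in one element of $\mathcal A$. This contradicts $|\gamma^0(u)-\gamma^0(u')|\ge\ell_*|u-u'|$.

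So the entropy is positive. By hypothesis, $\lambda_{k+1}(\omega)<0$ for $\bar\nu$-almost every $\omega$.

*Step 4: absolute continuity on unstable sets.* Identify backward orbits of $f$ and of $g$, and let $\hat f$ be the lift of $f$ to them. Since $f$ is Lipschitz, $\hat f$ maps $u$-null sets to $u$-null sets.

Suppose the natural extension of $\bar\omega$ gives positive measure to a $u$-null set $Z$. By ergodicity, the $u$-null set $\bigcup_{n\ge0}\hat f^nZ$ has full measure, and hence full $\hat\omega$-measure. This contradicts $(\ast)$, because the orbits $(\gamma^j(u))_j$ lie in one unstable set and $\gamma^0$ is an embedding.

*Step 5: the basin.* By Oseledets' theorem, at almost every $e(\gamma,u)$ there is a subspace of codimension $k$ that is exponentially contracted under forward iteration. By Step 2 it is complementary to $T^0$. Let $D_n$ be the norm of the map
$$\mathbb R^N/T^0\to\mathbb R^N/Dg^n(y^0)T^0$$
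induced by $Dg^n(y^0)$. The invariant function $\lambda^s=\lim\frac1n\log D_n$ is therefore negative at almost every $e(\gamma,u)$.

As $q\to\infty$, the functions
$$\tfrac1q\log m(Dg^q(y^0),T^0)\qquad\text{and}\qquad\max\{\tfrac1q\log D_q,-1\}$$
converge in $L^1(\hat\mu)$ to $\lambda^u$ and $\max\{\lambda^s,-1\}$. Their Birkhoff limits under the $q$-th iterate do too, because conditional expectation contracts $L^1$ and fixes invariant functions. So for some $q$, these Birkhoff limits are respectively positive and negative on a set of positive $(\nu\times\mathrm{Leb})$-measure.

By Fubini, choose $\gamma\in\operatorname{supp}\nu$, typical for Steps 1–4, for which this happens on a set $E\subset Q$ of positive measure. Put $\mu_*=\bar\omega_\gamma$. We may assume $\gamma^0(E)\subset\mathcal B(\mu_*)$. Lemma 4, with $G=g^q$, $\sigma=\gamma^0$ and $d_*=e^{-q}$, gives $\mathcal N$ and $a$.

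Finally, $\mathcal N$ contains all small translates of $\gamma^0$. By Fubini, $\mathcal B(\mu_*)$ has positive $N$-dimensional volume near $M$. There it equals $\pi^{-1}(\mathcal B(\mu_*)\cap M)$, so it has positive volume in $M$. Thus $\mu_*$ is an SRB measure of index $k$. ∎

**Proof of Theorem A.** Let $x\in H(\Sigma)$. Split the sum defining $\Psi_{p,\delta}$ into residue classes modulo $p$. Its terms are bounded above, so for some $i<p$,
$$\limsup_n\frac1n\sum_{j<n}\phi(g^jf^ix,T_{i+pj})>K.$$
The map $f^i|\Sigma$ is an embedding near $x$. Every $k$-dimensional $C^r$ submanifold is covered by countably many charts in it of scale at most $\ell_*$. Basins and empirical limits are unchanged along orbits. It therefore suffices to prove both assertions for $x=\sigma_0(t)$, for almost every expanding $t$ of a chart $\sigma_0$ in $M$.

The atoms are nested and their diameters tend to zero. Apply the martingale convergence theorem to the countably many sets $\sigma_0^{-1}\mathcal B(\mu_*)$, with $\mu_*$ an SRB measure of index $k$. For almost every $t\in Q_\infty$ and every such $\mu_*$, the density of this set in the level-$n$ atom of $t$ tends to $0$ unless $\sigma_0(t)\in\mathcal B(\mu_*)$. By (7) and the invariance of basins,
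$$\limsup_n\mathrm{Leb}\big(\sigma_n^{-1}\mathcal B(\mu_*)\big)>0\quad\Longrightarrow\quad\sigma_0(t)\in\mathcal B(\mu_*).\tag{14}$$

(a) Take a state given by Lemma 3, with base $\mu$. Then $\bar\mu$ is a limit of the $f$-empirical measures of $x$. If the second alternative fails, Proposition 5 applies and gives $(\mu_*,\mathcal N,a)$. The set $\{\gamma:\gamma^0\in\mathcal N\}$ is open and has positive $\nu$-measure. Hence $\sigma_n\in\mathcal N$ for infinitely many $n$. By (14), $x\in\mathcal B(\mu_*)$.

(b) The states with base supported in $\Lambda$ form a compact set, which does not depend on $\Sigma$. Proposition 5 gives each of them a triple $(\mu_*,\mathcal N,a)$, with $\mu_*$ supported in $\Lambda$. The condition $\nu\{\gamma^0\in\mathcal N\}>0$ is open in $\nu$. So there are finitely many triples such that each of these states satisfies the condition for one of them.

If $x$ is attracted to $\Lambda$, its state has base supported in $\Lambda$. The argument in (a) puts $x$ in one of the finitely many corresponding basins. ∎

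## 7. The corollaries and an example

The quantity $m$ is supermultiplicative along orbits, and its logarithm is bounded above for each fixed iterate. Cutting windows of length $p$ into windows of length $q$ therefore gives
$$\chi_p\ge\chi_q\qquad\text{whenever }q\text{ divides }p.\tag{15}$$

**Proof of Corollaries B and C.** If $r=\infty$, replace it by a finite $r$ with $c>R(f)/r$. Since $\theta/(1+\theta)\to1/r$ as $\theta\downarrow1/(r-1)$, we can choose $\theta>1/(r-1)$ and $R'>R(f)$ with $(1+\theta)c>\theta R'$.

Take $\delta=1$, and let $p$ be a large multiple of $q$. By (1), $\Gamma_1\le e^{pR'}/m$ for $A=Df^p$. If $\chi_q(x,T)>c$, then (15) gives
$$\Psi_{p,1}(x,T)\ge p\big((1+\theta)c-\theta R'\big)>K.$$
Theorem A(b) proves the first assertion of Corollary B.

For the second, work in a coordinate patch and fix $x$. The map $W\mapsto\wedge^k(Df^n(x)W)$ is a polynomial on the unit cube of $d\times k$ matrices, and its supremum is comparable to $\|\wedge^kDf^n(x)\|$. By (F3) and Borel–Cantelli, for almost every $W$ the plane $T=\operatorname{Im}W$ satisfies
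$$\operatorname{Jac}(Df^n(x)|T)\ge e^{-\sqrt n}\,\|\wedge^kDf^n(x)\|\quad\text{for all large }n.$$
By Fubini, one $W$ works for almost every $x$ in the patch.

We have $m(A,T)\ge\operatorname{Jac}(A|T)/\|\wedge^{k-1}A\|$. Also, since one-step Jacobians are bounded above,
$$\sum_{j\le n-q}\log\operatorname{Jac}(Df^q|T_j)\ge q\log\operatorname{Jac}(Df^n|T)-O(1).$$
Hence $\chi_q(x,T)\ge\chi_{k,q}(x)$ almost everywhere. Apply the first assertion to the discs parallel to $\operatorname{Im}W$ and use Fubini.

Corollary C is the case $\Lambda=M$, with $k=d$ and $q=1$ for (i), and $k=d-1$ for (ii). ∎

**Proof of Corollary D.** The set $\Lambda=\bigcap_nf^n(\overline U)$ is admissible, because $E^s$ is uniformly contracted. On the compact set $f(\overline U)$, the angle between the cone and $E^s$ is bounded below.

Let $T$ be a $k$-plane in the cone at a point of $f(\overline U)$. Every unit vector is a sum of uniformly bounded vectors in $T$ and in $E^s$. Domination gives $\|Df^p|E^s\|\le m(Df^p,T)$. Take $\delta=\min_M\|(Df^p)^{-1}\|^{-1}>0$. Then $\Gamma_\delta(Df^p,T)\le C_1$, with $C_1$ independent of $p$.

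Let $x\in H_{q,c}$ and $T\subset C(x)$. For a large multiple $p$ of $q$, (15) gives
$$\Psi_{p,\delta}(x,T)\ge pc-\theta\log C_1>K.$$
Foliate $U$ locally by smooth discs tangent to the cone, and apply Theorem A(b) and Fubini.

Conversely, let $x\in U\cap\mathcal B(\mu)$ with $\mu$ of index $k$. The average defining $H_{q,c}$ converges to $\frac1q\int\log m_q\,d\mu$. On $\Lambda$, the function $m_q$ is comparable, uniformly in $q$, to the least singular value of $Df^q$ on $TM/E^s$. So this integral tends to $\lambda_k(\mu)>0$ as $q\to\infty$. ∎

In this setting, the proof of Theorem A(a) gives each measure a disc in $\Lambda$, tangent to the cone, almost all of which lies in its basin. This is the input for the argument of [CV, §5.6] that one measure suffices when $f|\Lambda$ is transitive, so that argument applies unchanged.

**Example: positive Lyapunov exponents do not suffice.** Let $h(x)=4x(1-x)$. In a coordinate patch of a $3$-manifold, take a $C^\infty$ map with
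$$f(x,y,z)=\begin{cases}(h(x),\,4y,\,z/4)&\text{near }[0,1]\times[0,1]\times[0,3],\\(y-2,\,z/4,\,x+2)&\text{near }[0,1]\times[2,3]\times[0,3].\end{cases}$$
Let $B_l=[0,1]\times4^{-l}[2,3]\times[2,3]$, with coordinates $(a_1,a_2,a_3)=(x,\,4^ly-2,\,z-2)$. Then $f^{l+1}$ maps $B_l$ to $B_{l+1}$ by
$$(a_1,a_2,a_3)\mapsto(a_2,\,a_3,\,h^l(a_1)).$$

So on $B_1$, the matrix $Df^n$ is a permutation matrix times a diagonal matrix. The diagonal entries are $4^{O(\sqrt n)}(h^{n_i})'(a_i)$, with $n_i=n/3+O(\sqrt n)$. The map $h$ has exponent $\log2$ almost everywhere. Hence, at almost every point of $B_1$,
$$\tfrac1n\log\|(Df^n)^{-1}\|\to-\tfrac13\log2.$$
However, every empirical limit of a point of $B_1$ is carried by the segment $\{y=z=0\}$. No such point lies in the basin of an absolutely continuous measure. Thus Corollary C(i) fails if the product of norms is replaced by the norm of the product.
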